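\documentclass[a4paper,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\ls}{\leqslant}
\newcommand{\rs}{\geqslant}
\newcommand{\scri}{\mathscr{I}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ts}{t_\star}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}{Lemma}[subsection]
\newtheorem{defi}{Definition}[subsection]
\newenvironment{pf}{\par\noindent{\bf Proof :} }{\hfill$\square$\par\medskip}

\begin{document}

\title{Weak cosmic censorship for the $2+1$ dimensional Einstein--Vlasov
system in the case of asymptotically anti-de Sitter spacetimes.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper proves weak cosmic censorship for the Einstein--Vlasov system in
$2+1$ dimensions with negative cosmological constant, a model which has black
holes. For all smooth, maximal, asymptotically anti-de Sitter data on the plane
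with compactly supported matter, the conformal infinity of the maximal
development is complete. We assume no symmetry, smallness or genericity. The
closest earlier result \cite{cic} treats generic circularly symmetric scalar
fields. Two kinds of breakdown have to be excluded. Interior singularities are
ruled out by a convexity property of the distance to a maximal surface. The
escape of matter to infinity in finite time is ruled out by an estimate for the
holonomy of null cones.
\end{abstract}

\tableofcontents

\section{Cosmic censorship in $2+1$ dimensions :}

\subsection{Introduction :}

Let $(M,g)$ be a time-oriented Lorentzian manifold of dimension $2+1$. Let
$f\rs0$ be a function on its bundle of future unit timelike vectors which is
constant along the geodesic flow. The Einstein--Vlasov system with cosmological
constant $-1$ is
\begin{equation}\label{ev}
Ric-\tfrac12Rg-g=T,\qquad T_x=\int f(x,p)\,p^\flat\otimes p^\flat\,d\mu(p),
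\end{equation}
where $d\mu$ is the area element of the unit hyperboloid. A \emph{particle} is
a geodesic in the support of $f$, parametrized by proper time. The tensor $T$
satisfies the dominant energy condition, and $T(V,V)\rs0$ for \emph{every}
vector $V$.

A spacelike surface with future unit normal $\nu$ and second fundamental form
$k=g(D\nu,\cdot)$ is \emph{maximal} if $tr\,k=0$. Its Gauss curvature $K$ and
the tensor $k$ then obey the constraints
\begin{equation}\label{con}
K=-1+T(\nu,\nu)+\tfrac12|k|^2,\qquad div\,k=T(\nu,\cdot).
\end{equation}
The lapse $n$ of a foliation by such surfaces solves
\begin{equation}\label{lapse}
\Delta n=\big(|k|^2+Ric(\nu,\nu)\big)n,\qquad Ric(\nu,\nu)\rs2 .
\end{equation}

Vacuum regions are locally isometric to anti-de Sitter space $AdS$. The vacuum
ends which satisfy the reflecting boundary conditions of Brown and Henneaux
\cite{bh} are known explicitly \cite{ban}. Put $\xi^\pm=\varphi\pm t$, with
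$\varphi\in\R/2\pi\mathbb Z$, and let $L_\pm=L_\pm(\xi^\pm)$ be arbitrary
smooth $2\pi$-periodic functions. The model end is $\B=\{0<z<z_{max}\}$ with
the metric
\begin{equation}\label{ban}
\bar g=z^{-2}\Big(dz^2+(d\xi^++z^2L_-\,d\xi^-)(d\xi^-+z^2L_+\,d\xi^+)\Big).
\end{equation}
Its conformal boundary is the cylinder $\{z=0\}$. The choice $L_\pm=-1/4$ gives
$AdS$, and positive constants give the BTZ black holes \cite{btz}. We call $z$
the \emph{depth}.

\begin{defi}
An admissible data set $(\Sigma,g_0,k_0,f_0)$ is a smooth solution of
\eqref{con} with $tr\,k_0=0$ such that :

1) $\Sigma$ is diffeomorphic to $\R^2$.

2) $f_0\rs0$ has compact support in position and momentum.

3) Outside a compact set, $(g_0,k_0)$ is induced on a graph $t=w(\varphi,z)$ in
a model end. Here $w$ is $C^1$ up to $z=0$ and $\partial_\varphi^jw=O(z^2)$ for
$j\ls2$.
\end{defi}

\begin{defi}
A development is a smooth solution $(M,g,f)$ of \eqref{ev} inducing the data on
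$\Sigma$, together with an open set $\scri\subset\{z=0\}$ containing $\{t=0\}$
and an isometric identification of a neighborhood of $\scri$ in $\B$ with an
open subset of $M$. This identification must be compatible with 3), and the
closed disk $\bar\Sigma$ must be a Cauchy surface of the manifold with timelike
boundary $\bar M=M\cup\scri$.
\end{defi}

Any region of $\B$ identified in this way with a region of $M$ is called a
\emph{collar}. The solution is prescribed near $\scri$, so the local theory is
that of the Cauchy problem \cite{cb,rin}. The usual gluing of developments
\cite{cbg,sb} then gives the following standard statement.

\begin{thm}{\bf [Local theory]}
Every admissible data set has a maximal development, into which all its
developments embed.
\end{thm}

Penrose's weak cosmic censorship conjecture \cite{pen} asserts that, for
generic data, observers at infinity exist for all time and never see a
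singularity. Christodoulou \cite{chr} proved a version of it for spherically
symmetric scalar fields in $3+1$ dimensions. The closest result to ours is due
to Cicortas \cite{cic} :

\begin{thm}
For the Einstein--scalar field system in $2+1$ dimensions with negative
cosmological constant, generic circularly symmetric data of class $C^m$,
$m\rs2$, do not develop naked singularities.
\end{thm}

For collisionless matter we need neither symmetry nor genericity.

\begin{thm}\label{main}{\bf [Main theorem]}
The maximal development of every admissible data set has a complete conformal
infinity, that is $\scri=\R\times S^1$. In particular, for every point $Q$ of
this cylinder, $J^-(Q)\cap J^+(\bar\Sigma)$ is compact in $\bar M$.
\end{thm}

\subsection{Remarks on the theorem :}

The admissible class is large. Take any smooth conformally compact metric $g_0$
on the disk with $K\rs-1$, and with $K=-1$ near the boundary. Put $k_0=0$ and
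$f_0=(K+1)\chi(|p|^2)$, where $\chi$ is a suitably normalized bump function.
This is admissible, with $w=0$ and $L_+=L_-$. If a closed geodesic surrounds
the matter, the development contains a BTZ event horizon. So one cannot hope
for geodesic completeness in Theorem \ref{main}.

Collapse to BTZ black holes was exhibited for dust in \cite{rm} and for point
particles in \cite{mat}. Circularly symmetric scalar fields were studied
numerically in \cite{pc,bj}. For Vlasov matter, black hole formation is known
in spherical symmetry \cite{akr}, and small data results in $2+1$ dimensions
are due to Fajman \cite{faj}. We know of no earlier proof of weak cosmic
censorship for all large data without symmetry, in a model with continuous
matter and black holes. Our theorem does not cover massless particles,
non-maximal data or other topologies. It says nothing about the interior of the
black holes.

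\medskip
The proof has three parts.

$\alpha$) \emph{There is no singularity while the matter stays away from
$\scri$.} Let $\tau$ be the Lorentzian distance to a maximal surface. Since $k$
is traceless, the absence of focal points bounds both of its eigenvalues. This
makes $\tau^{3/2}$ convex along particles. Energies are then $O(\tau^{-1/2})$
and the curvature is $O(\tau^{-3/2})$, which is below the scale invariant rate
$\tau^{-2}$.

$\beta$) \emph{At depth $z$ the metric is within $O(z)$ of $\bar g$, even where
matter is present.} The holonomy of a sector of a null cone is bounded by the
holonomy at infinity, which is fixed. This bounds the flux of matter through
the sector.

$\gamma$) \emph{Particles do not reach $\scri$ in finite time.} Part $\beta$)
gives no bound on the connection. Combined with convexity, however, it shows
that the energy of a particle changes by a factor $1+O(z)$ during a time of
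order $z$.

\medskip
The positivity of the holonomy was found by Carroll, Farhi, Guth and Olum
\cite{cfgo} for point particles, and extended by Menotti and Seminara \cite{ms}
to matter obeying the dominant energy condition. The inequality $T\rs0$ is a
curvature bound in the sense of Andersson and Howard \cite{ah}, and Lemmas
\ref{comp} and \ref{conv} i) are infinitesimal forms of the comparison theory
of Alexander and Bishop \cite{ab}. The idea of controlling null cones by a
curvature flux comes from Klainerman and Rodnianski \cite{kr}.

\subsection{Basic geometric control :}

By time reversal it is enough to treat the future. Let $M$ be the maximal
development, and suppose for a contradiction that
$$\ts=\sup\{t:\ [0,t]\times S^1\subset\scri\}<\infty .$$
Unless stated otherwise, the constants $c,C>0$ depend only on $L_\pm$, $w$ and
$\ts$.

The causal relation of $\bar M$ is closed, and causal diamonds of compact sets
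are compact. The flow of a timelike vector field tangent to $\scri$ gives a
projection $\pi:\bar M\simeq\R\times\bar\Sigma\to\bar\Sigma$ (see \cite{afs}).
We orient $\bar\Sigma$ so that $\varphi$ increases counterclockwise.

Norms and balls in $\B$ refer to the Riemannian metric
$e=z^{-2}(dt^2+d\varphi^2+dz^2)$. Around each $Q\in\{z=0\}$, on a Euclidean
half-ball of fixed radius, there are \emph{Poincar\'e coordinates} in which
$\bar g=z^{-2}(dz^2+d\xi^+d\xi^-)$. They differ from the original coordinates,
centered at $Q$, by terms of second order.

\subsubsection{Convexity :}

Write $\mathcal K(V,W)=g(R(V,W)W,V)$. In dimension three, \eqref{ev} gives
\begin{equation}\label{sec}
\mathcal K(V,W)=-\big(g(V,V)g(W,W)-g(V,W)^2\big)+T(V\times W,V\times W).
\end{equation}

\begin{lem}\label{comp}
Let $c$ and $\bar c$ be geodesic segments in $M$ and $AdS$. Let $I$ be a
parallel family of linear isometries along them with $I\dot c=\dot{\bar c}$.
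Let $V_s$, $s\in\R^m$, be a smooth family of vector fields along $c$ with
$V_0=0$. Then $c_s=\exp V_s$ and $\bar c_s=\exp IV_s$ satisfy, pointwise,
$$g(\dot c_s,\dot c_s)\ls g_{AdS}(\dot{\bar c}_s,\dot{\bar c}_s)+O(|s|^3).$$
\end{lem}

\begin{pf}
Up to $O(|s|^3)$, the left side is
$g(\dot c+\dot V_s,\dot c+\dot V_s)-\mathcal K(V_s,\dot c)$. The same formula
holds in $AdS$. By \eqref{sec} the difference is
$-T(V_s\times\dot c,V_s\times\dot c)\ls0$.
\end{pf}

\begin{lem}\label{conv}
Let $\tau(x)$ be the supremum of the lengths of the future causal curves from
$x$ to a set $S$, inside a given open set. Suppose that along a unit timelike
geodesic $\gamma$ the function $\tau$ is positive, continuous and realized by
geodesics.

i) If $S$ is a point and $\tau<\pi/2$, then $(\cos\tau)''+\cos\tau\ls0$ along
$\gamma$, in the sense of distributions.

ii) If $S$ is a maximal surface and the maximizers end in its interior, then
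$\tau^{3/2}$ is convex along $\gamma$.
\end{lem}

\begin{pf}
It suffices to find a smooth support function at each point of $\gamma$. In
$AdS$ one has $D^2\cos\tau=(\cos\tau)g_{AdS}$, so i) follows from Lemma
\ref{comp}.

For ii), let $c:[0,\tau]\to M$ be a maximizer, with unit tangent $U$. Vary it
so that the initial point moves along a geodesic and the final point moves in
$S$. If $V$ is the normal part of the variation field, the length $l$ satisfies
$$l''=-\int_0^\tau\big(|\dot V|^2-\mathcal K(V,U)\big)d\sigma
+k(V(\tau),V(\tau)),$$
and $\mathcal K(V,U)\rs0$. First take $V=(\sigma/\tau)W$, with $W$ parallel and
of unit length. Since $c$ maximizes, $k(W,W)\ls1/\tau$. As $k$ is traceless and
$S$ has dimension two, also $k(W,W)\rs-1/\tau$.

Now write $\dot\gamma=EU+p_\perp$ and take $V=(1-\sigma/2\tau)p_\perp$, with
$p_\perp$ parallel. Then $l'=-E$ and
$$l''\rs-\frac{|p_\perp|^2}{4\tau}-\frac{|p_\perp|^2}{4\tau}
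\rs-\frac{l'^2}{2l}.$$
Thus $(l^{3/2})''\rs0$, and $l$ touches $\tau\circ\gamma$ from below.
\end{pf}

\subsubsection{Holonomy :}

Let $y^\pm$ be the coordinates (angle $\pm$ time) on the boundary of $AdS$. The
identity component of the isometry group acts by a projective map on each of
the two circles $y^\pm\bmod2\pi$. Let $G$ be the group of lifts to $\R$ of
orientation preserving projective maps, ordered pointwise. Rolling $AdS$ along
a curve in $M$ gives its \emph{development}. Since $M$ is contractible, each
loop has a holonomy $h=(h^+,h^-)\in G\times G$.

The curvature of this connection is the last term in \eqref{sec}. Consider a
small clockwise loop bounding an achronal surface element with future normal
$\nu\,dA$. Its holonomy is the infinitesimal counterclockwise rotation about
the vector $P=-T(\nu,\cdot)^\sharp dA$, which is future causal or zero. Let $P$
be based at the point $(\xi_0^\pm,z)$, in Poincar\'e coordinates. Then the
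rotation acts on the boundary by the vector fields
$q^\pm\partial_{\xi^\pm}$, where
\begin{equation}\label{rot}
q^\pm=\frac z2(P^0\pm P^1)\pm P^2(\xi^\pm-\xi_0^\pm)
+\frac{P^0\mp P^1}{2z}(\xi^\pm-\xi_0^\pm)^2 .
\end{equation}
Here $P^0,P^1,P^2$ are the orthonormal components along the $t$, $\varphi$ and
$z$ axes, the last two suitably oriented. Since $P$ is future causal,
$q^\pm\rs0$. We call such an infinitesimal rotation \emph{positive}.

\begin{lem}\label{prod}
Let $S\subset M$ be a compact achronal Lipschitz graph over a disk with
piecewise smooth boundary, and let $x\in\partial S$. Suppose that $S$ is
covered by arcs issuing from $x$ which meet only at their endpoints, and whose
projections have bounded length and curvature. Then the clockwise holonomy of
$\partial S$ is a limit of products $\exp Z_1\cdots\exp Z_m$, with
$\max|Z_i|\to0$. Each $Z_i$ is a positive rotation based at a point of the
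development of one of the arcs.
\end{lem}

\begin{pf}
Divide $S$ into $m=O(\delta^{-2})$ cells of size $\delta$. In the central part
of each cell choose a point interior to an arc, using a different arc each
time. The sub-arcs from $x$ to these points are disjoint. Hence the thin loops
around them, taken in the order in which they leave $x$, have product
$\partial S$ in the fundamental group of the punctured disk.

Retract the punctured disk onto the edges of the cells. Each thin loop becomes
the boundary of a cell, joined to $x$ by a path of bounded length which follows
the arc at distance $O(\delta)$. The transports along this path and along the
arc differ by $O(\delta)$. So the holonomy of the loop is
$\exp Z_i+O(\delta^3)$, with $Z_i=O(\delta^2)$ as stated. The total error is
$O(\delta)$.
\end{pf}

The constants in this proof depend on $S$, but the conclusion contains none.
Any choice of arcs shows that the clockwise holonomy of an achronal disk
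satisfies $h^\pm\rs id$.

The universal cover of $\B$ has a developing map $\mathcal D$ into $AdS$, with
increasing boundary values $y^\pm(\xi^\pm)$. Given $Q\in\scri$, we translate
the coordinates so that $\xi^\pm(Q)=0$. We normalize $\mathcal D$ by
$y^\pm(\xi)=\xi+O(\xi^3)$, so that the $2\tan(y^\pm/2)$ are Poincar\'e
coordinates. Since the $L_\pm$ are periodic, $c\ls(y^\pm)'\ls C$ and
$|(y^\pm)''|\ls C$ on $[-20,20]$, uniformly in $Q$.

\begin{lem}\label{wrap}
Let $\mathcal N$ be an achronal Lipschitz graph over $\bar\Sigma$. Consider a
simple arc in $\mathcal N$ from $Q\in\scri$ to $Q'\in\scri$, with piecewise
smooth projection. Lift $Q'$ by following $\partial\mathcal N$ counterclockwise
from $Q$, so that its coordinates $\xi'^\pm$ lie in $[0,2\pi]$. Write the
continuation of $\mathcal D$ along the arc as $h\circ\mathcal D$ near $Q'$, and
put $\phi^\pm=h^\pm\circ y^\pm$. Then, for each sign,
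\begin{equation}\label{H}
y(\xi)\ls\phi(\xi)\ls y(\xi-2\pi)+2\pi\qquad\text{for all }\xi,
\end{equation}
\begin{equation}\label{dist}
\phi'\ls C,\qquad|\phi''|\ls C\phi'\qquad\text{on }[-10,10].
\end{equation}
\end{lem}

\begin{pf}
The arc cuts $\mathcal N$ into two disks. We may trim them slightly, since the
connection is flat near $\scri$. Their clockwise holonomies are $h$ and some
$h_2$, both $\rs id$. The product $hh_2$ is the holonomy of a clockwise turn
around the collar, which is the map $y(\xi)\mapsto y(\xi-2\pi)+2\pi$. To check
the lift to $G$, deform $L_\pm$ to $-1/4$, where this holonomy is trivial. Thus
$id\ls h\ls hh_2$, which is \eqref{H}.

By \eqref{H}, $\phi$ maps $[\xi-1,\xi+1]$ into an interval of length at most
$2\pi-c$. In affine charts, $h$ is therefore a bounded M\"obius map on an
interval of fixed size centered at $y(\xi)$. This gives \eqref{dist}.
\end{pf}

\subsection{Geometry near infinity :}

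Fix an integer $N$ with $1/N<\min(1,\ts/10)$. Put $a_0=0$ and
$a_j(\varphi)=\frac1{2N}\cos(N\varphi+j\pi/2)$ for $1\ls j\ls4$. Define
$$v_j(x)=\sup\{t(Q)+a_j(\varphi(Q)):\ Q\in\scri\cap J^-(x)\}.$$
Suppose $v_0(x)>\ts/3$. Each supremum is then attained, and only at points with
$t(Q)\rs v_0(x)-1/N>0$. A causal curve from such a point to $x$ is an achronal
null geodesic. It is transverse to $\scri$ and orthogonal at $Q$ to the level
curve of $t+a_j$. We call it a \emph{ray} of $x$. If $x_i\to x$, rays of $x_i$
subconverge to rays of $x$.

Given a ray $\lambda$, follow the null geodesic of $\B$ which agrees with it
near $Q$, up to the same affine parameter. We obtain a point $X_\lambda$ and,
by parallel transport, an isometry $I_\lambda:T_xM\to T_{X_\lambda}\B$. The
\emph{depth of the ray} is $z(X_\lambda)$. It is infinite, by convention, if
the model geodesic leaves $\B$.

Let $\bar v_j$ be the smooth optical function near the boundary of $\B$ with
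\begin{equation}\label{vbar}
\bar v_j=t+a_j(\varphi)-z\sqrt{1-a_j'(\varphi)^2}+O(z^2).
\end{equation}
If $\lambda$ realizes $v_j(x)$ and has small depth, then
$v_j(x)=\bar v_j(X_\lambda)$. Around each angle there is an interval of fixed
length on which $|a_j'|\rs1/4$ for $j=1$ or for $j=2$. Over this interval
$(\bar v_0,\bar v_j,\bar v_{j+2})$ is a coordinate system near $z=0$. We define
the corresponding \emph{chart} by
$$\Theta=(\bar v_0,\bar v_j,\bar v_{j+2})^{-1}\circ(v_0,v_j,v_{j+2}).$$

\begin{thm}\label{far}
There is $z_0>0$ with the following property. Call $x$ \emph{far} if
$v_0(x)\rs\ts/2$ and $x$ has a ray of depth $z\ls z_0$. At a far point :

i) If the ray $\lambda$ realizes $v_j(x)$, then as $V\to0$
$$v_j(\exp_xV)\rs\bar v_j(\exp_{X_\lambda}I_\lambda V)-O(|V|^3).$$

ii) $\Theta$ is a bi-Lipschitz homeomorphism near $x$. For every ray $\lambda$
of $x$ and every element $A$ of the Clarke differential of $\Theta$ at $x$,
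$$d_e(\Theta(x),X_\lambda)\ls Cz,\qquad|AI_\lambda^{-1}-Id|\ls Cz,$$
where the matrices are taken in the coordinates $(t,\varphi,z)$.
\end{thm}

\begin{pf}
This is done in section 2.
\end{pf}

{\it Remarks :} A far point thus has coordinates $(t,\varphi,z)$, well defined
up to $O(z^2)$, and $g=\bar g+O(z)e$ in any chart. We decrease $z_0$ whenever
this is convenient.

Consider a curve starting at $\Theta(x)$ and staying over the angular interval
of the chart, in $\{z\ls z_0/2,\ t\rs0.6\ts\}$. It lifts uniquely to a curve of
far points, as long as the lift stays in a compact subset of $M$.

If the rays of a far point $x$ all lie in a collar, then $\Theta(x)=x$.

\subsection{Maximal disks near infinity :}

Fix $t_1<\ts$. Take $R$ so small that
$$\mathcal C=\{0<z\ls10R,\ -50R\ls t\ls t_1+50R\}$$
is a collar, and take $\zeta\ll R$. For $0\ls s\ls t_1$ let $\Gamma_s$ be the
circle $\{z=\zeta,\ t=s+w\}$. A \emph{maximal disk} $\Sigma_s$ is a compact
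spacelike maximal disk with boundary $\Gamma_s$ which does not meet the part
$z<\zeta$ of $\mathcal C$. For $s=0$ the data provide one.

Let $S_s$ be the union of $\Sigma_s$ and the annulus
$\{0\ls z\ls\zeta,\ t=s+w\}$. The projection $S_s\to\bar\Sigma$ is a covering,
hence a homeomorphism. So $S_s$ is an acausal Cauchy surface. In this
subsection the constants do not depend on $t_1$, $R$ or $\zeta$.

\begin{lem}\label{short}
Two points of $\Gamma_s$ with angular separation $\theta$ are at distance at
least $2\log(\theta/\zeta)-C$ in $\Sigma_s$.
\end{lem}

\begin{pf}
The curvature vector of $\Gamma_s$ is spacelike, points inward and has length
$1+O(\zeta^2)$. The geodesic curvature of $\Gamma_s$ in $\Sigma_s$ is this
length times a hyperbolic cosine. It therefore exceeds $\kappa=1-C\zeta^2$.

Attach to $\Sigma_s$ the hyperbolic end $db^2+(\cosh b+\kappa\sinh b)^2dl^2$,
$b\rs0$, where $l$ is arc length on $\Gamma_s$. The corner carries positive
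curvature, and $K\rs-1$ on $\Sigma_s$ by \eqref{con}. So we can round off the
corner keeping $K\rs-1$, with an arbitrarily small change of distances. The
length of $\Gamma_s$ is comparable to $1/\zeta$. Hence the new end has the form
$$z^{-2}\big(dz^2+(1+Lz^2)^2d\vartheta^2\big),\qquad 0\ls L\ls C,$$
with $\vartheta$ proportional to $l$, and $\Gamma_s$ lies at a depth comparable
to $\zeta$.

Join the ideal points $0$ and $\vartheta$ by a minimizing geodesic. The proof
of Lemma \ref{wrap} applies to it, with the hyperbolic plane in place of $AdS$,
because the curvature of the rolling connection is now $K+1\rs0$. The geodesic
develops onto the hyperbolic line from $0$ to $\phi(\vartheta)$. The length of
its part $\{z\rs\epsilon\}$ is therefore
$$\log\frac{4\sin^2(\phi(\vartheta)/2)}{\epsilon^2\phi'(\vartheta)}+o(1).$$
By \eqref{H} and \eqref{dist} this is at least $2\log(\theta/\epsilon)-C$. It
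is also at most $d+2\log(\zeta/\epsilon)+C$, where $d$ is the distance to be
estimated.
\end{pf}

\begin{lem}\label{lag}
There is $c_0\in(0,1)$ such that the following holds. Let $x\in\Sigma_s$ lie in
$\mathcal C$, or be far with $t\rs0.7\ts$ and $z\ls z_0/4$. Then its
coordinates satisfy
\begin{equation}\label{nolag}
|t-s|\ls(1-c_0)z,\qquad d(x,\Gamma_s)\rs\log(z/\zeta)-C .
\end{equation}
\end{lem}

\begin{pf}
Use the coordinates of $\mathcal C$ in the first case and a chart in the
second. Locally $\Sigma_s$ is a graph $t=F(\varphi,z)$ with
$|\nabla F|\ls1+Cz$. Denote the coordinates of $x$ by $(t_x,\varphi_x,z_x)$.
Since $\Sigma_s$ is compact, we can lift to it two paths in the $(\varphi,z)$
plane. The first goes radially from $x$ to $z=\zeta$. The second first
increases $\varphi$ by $z_x$, and then goes radially to $z=\zeta$. Both lifts
end on $\Gamma_s$, and both have length at most $\log(z_x/\zeta)+C$.

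Any point of $\Gamma_s$ has angular separation at least $z_x/2$ from one of
their endpoints. So Lemma \ref{short} gives the second inequality.

Along the first path put $\omega=1+Cz-|dF/dz|\rs0$. Then
$$0\ls\int_\zeta^{z_x}\omega\,dz\ls\sigma-\zeta,\qquad
\sigma:=z_x-|t_x-s|+C'z_x^2 .$$
The length element is at most $(1+Cz)\,dz/z$, and also at most
$C\sqrt\omega\,dz/z$. Use the first bound for $z\ls\sigma$. For $z\rs\sigma$
use the second one and the Cauchy--Schwarz inequality. The first path then has
length at most $\log(\sigma/\zeta)+C$. Applying Lemma \ref{short} to the union
of the two paths, we get
$$2\log(z_x/\zeta)\ls\log(\sigma/\zeta)+\log(z_x/\zeta)+C .$$
Hence $\sigma\rs cz_x$, which is the first inequality since $z_x$ is small.
\end{pf}

\subsection{Continuation of the maximal foliation :}

\begin{lem}\label{ell}
Suppose that on $\Sigma_s$ the components of $T$ in orthonormal frames
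containing $\nu$ are bounded by $\Lambda^2$, with $\Lambda\rs1$. Let $n>0$
solve \eqref{lapse}. Then, at distance at least $2$ from the boundary,
$$|k|+|\nabla\log n|\ls C\Lambda,$$
with $C$ universal.
\end{lem}

\begin{pf}
Let $d$ be the distance to the boundary. We claim that
$\min(d,1)|k|\ls C\Lambda$. Otherwise take a sequence of counterexamples. In
each, choose a point where $\min(d,1)|k|$ is largest, and rescale so that
$|k|=1$ there. On the rescaled unit ball $|k|\ls1+o(1)$, $div\,k=o(1)$ and
$K=\frac12|k|^2+o(1)$. After pulling back by the exponential map, the
injectivity radius is bounded below.

In harmonic coordinates the metrics subconverge in $C^{1,\alpha}$. The
divergence is elliptic on traceless symmetric tensors, so the tensors $k$
subconverge uniformly. The limit is smooth, $k$ is a holomorphic quadratic
differential, and $|k|$ has an interior maximum equal to $1$. This contradicts
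$\Delta\log|k|=2K=|k|^2$.

It follows that $|K|\ls C\Lambda^2$ and $|\Delta n|\ls C\Lambda^2n$ where
$d\rs1$. The Harnack inequality and the $W^{2,p}$ estimate at scale
$c/\Lambda$, again in the tangent space, bound $\nabla\log n$.
\end{pf}

\begin{thm}\label{bulk}
If $R$ and $\zeta/R$ are small enough, there is a smooth family of maximal
disks $\Sigma_s\subset M$ for $0\ls s\ls t_1$.
\end{thm}

\begin{pf}
The Dirichlet problem for \eqref{lapse} is uniquely solvable. So the implicit
function theorem continues any maximal disk to nearby values of $s$, with
positive lapse. A spacelike surface is transverse to the timelike cylinder
$z=\zeta$, so the disks stay on its inner side. Suppose the family is defined
on $[0,s_*)$, with $s_*\ls t_1$. We must show that it has a smooth spacelike
limit.

\medskip
{\bf Estimate for the lapse :}
Let $x\in\Gamma_s$. Choose Poincar\'e coordinates in which
$x=(t,\varphi,z)=(0,0,\zeta)$ and $\Gamma_s$ is given by $t=O(\varphi^2)$,
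$z=\zeta+O(\varphi^2)$. For $A=\pm c_0R/4$ put
$$Y=z^{-1}\big(t^2-2At-\varphi^2-z^2+\zeta^2\big).$$
This is the restriction to $AdS$ of a linear function on $\R^{2,2}$. So
$D^2Y=Yg$, and $\Delta Y=2Y$ on $\Sigma_s$.

Consider the part of $\Sigma_s$ where $\varphi^2+z^2\ls R^2$. On $\Gamma_s$ we
have $zY=-(1+O(R))\varphi^2\ls0$. On the rest of its boundary, \eqref{nolag}
gives $|t|\ls(1-c_0/2)R$, and so $zY\ls\zeta^2-c_0R^2/2<0$. By the maximum
principle $Y\ls0$, while $Y(x)=0$. Differentiating along the inward conormal at
$x$, for both signs of $A$, gives $|dt/dz|\ls\zeta/|A|\ls1/2$.

The disks are therefore uniformly spacelike along their boundaries. There
$n=-g(\partial_t,\nu)\ls C/\zeta$. By \eqref{lapse} the same bound holds
everywhere. For the rest of this proof the constants may also depend on the
solution, $R$, $\zeta$ and $s_*$.

\medskip
{\bf Estimate for the momenta :}
Fix $s_0<s_*$ with $s_*-s_0\ll c_0R$, and consider the slab swept out by the
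$\Sigma_s$, $s_0\ls s<s_*$. Let $\Omega$ be the part of the slab outside
$\mathcal C\cap\{z<R\}$. It contains all the matter. By \eqref{nolag}, a causal
curve in the slab which meets $\Omega$ cannot enter $\{z<c_0R/4\}$. If
$\zeta/R$ is small, it therefore stays at distance at least $10$ from the
boundaries of the disks.

Let $E=-g(p,\nu)$, and suppose that $E$ is unbounded on the support of $f$ in
the slab. Then there are $s$ arbitrarily close to $s_*$ for which the maximum
$P$ of $E$ over $[s_0,s]$ is arbitrarily large and is attained on $\Sigma_s$,
by a particle $\gamma$. Since $f\ls\sup f_0$, we have $|T|\ls CP^3$ on
$[s_0,s]$. So Lemma \ref{ell} applies with $\Lambda=CP^{3/2}$.

Let $\tau$ be the distance to $\Sigma_s$. Let $\sigma$ be the proper time
remaining along $\gamma$ until $\Sigma_s$. By Lemma \ref{conv} ii),
$\tau^{3/2}$ is a convex function of $\sigma$, and it vanishes at $\sigma=0$.
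On $\Sigma_{s_0}$ we have $\tau\ls C$, since $n$ is bounded. We also have
$\sigma\rs c$ there, by compactness of the support up to the time
$(s_0+s_*)/2$. Hence
\begin{equation}\label{key}
\tau^{3/2}\ls C\sigma\qquad\text{along }\gamma .
\end{equation}

Go back along $\gamma$ from $\Sigma_s$ to the point $x$ where $\int n\,ds$
reaches the value $l=\epsilon/\Lambda$. Here $\epsilon$ is a small universal
constant. This point exists for large $P$, because $\int n\,ds\rs\sigma$. The
geodesic equation gives $|d\log E|\ls C\Lambda n\,ds$. So $E\rs P/2$ on this
arc, and $\sigma(x)\ls2l/P$.

Now follow the normal curve of the foliation from $x$. Let $\delta$ be its
distance to $\gamma$ inside each disk. As long as $\Lambda\delta\ls1$, Lemma
\ref{ell} gives $d\delta/ds\ls Cn|_\gamma$. Thus $\delta\ls Cl$, and
$n\rs\frac12n|_\gamma$ on the normal curve. This shows that $\tau(x)\rs l/2$.
Now \eqref{key} gives $l^{3/2}\ls Cl/P$, that is
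$$P\ls C\Lambda^{1/2}\ls CP^{3/4}.$$
This is false for large $P$. Hence $E$ is bounded, and so are $k$ and
$\nabla\log n$ at distance at least $2$ from the boundary.

\medskip
{\bf Higher derivatives :}
View $f$ as a function on the orthonormal frame bundle, by evaluating it on the
timelike vector of the frame. Let $Z$ stand for any standard horizontal or
vertical vector field, and let $H_0$ generate the geodesic flow. Then $H_0f=0$,
and $[H_0,Z]$ is a combination of the fields $Z$ with coefficients affine in
$T$. Schematically,
$$H_0Z^mf=(1+T)Z^mf+\sum_{0<j<m}Z^jT\cdot Z^{m-j}f .$$
Since $E$ is bounded on the support, $Z^jT$ is bounded there in terms of the
suprema of the $Z^if$, $i\ls j$. Particles spend a bounded proper time in the
slab. Induction on $m$ and Gronwall's lemma therefore bound every $Z^mf$. This
bounds all covariant derivatives of the curvature, in frames containing $\nu$.
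By \eqref{con} and elliptic regularity, all derivatives of the data induced on
$\Sigma_s$ are uniformly bounded at distance at least $3$ from the boundary.

\medskip
{\bf End of the proof :}
Since $nk$ is bounded, the induced metrics stay uniformly equivalent along the
normal flow, away from the boundary. So the local existence theorem develops
the part of $\Sigma_s$ at distance at least $5$ from the boundary for a proper
time independent of $s$. Attach this local solution to the past of $S_s$. The
result is a development, so it embeds in $M$.

The normal curves from $\Sigma_s$ which meet $\Omega$ have bounded acceleration
and length at most $C(s_*-s)$. For $s$ close to $s_*$ they stay in a compact
part of this local solution. The rest of the slab lies in $\mathcal C$. The
slab is therefore relatively compact in $M$.

We now use Bartnik's gradient estimate \cite[Theorem 3.1]{bar}: compact maximal
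surfaces lying in a fixed compact set are uniformly spacelike if they are so
along their boundaries. The disks thus solve a uniformly elliptic Dirichlet
problem with smooth boundary values. They converge smoothly to a maximal disk
$\Sigma_{s_*}$.
\end{pf}

Since $t_1<\ts$ was arbitrary, a surface $S_s$ exists for every $s<\ts$.

\subsection{Particles near infinity :}

Put $u=t+(1-c_0/2)z$, which is a time function near the boundary of $\B$. Let
$z_1\ll z_0$ be a small constant. Let $\mathcal R$ be the set of far points
which satisfy, in some chart,
$$z\ls z_1,\qquad t\rs0.8\ts,\qquad u\ls\ts .$$

\begin{lem}\label{room}
i) Let $s<\ts$. A far point with $z\ls2z_1$, $t\rs0.75\ts$ and $u<s+c_0z/4$
lies in the past of $S_s$.

ii) There is $r>0$ such that, for each $x\in\mathcal R$, the chart maps a
relatively compact neighborhood of $x$ homeomorphically onto the ball
$B(\Theta(x),r)$.
\end{lem}

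\begin{pf}
i) Along a ray of the point, the coordinates follow the model geodesic up to
$O(z^2)$. The function $u-c_0z/4$ increases along that geodesic. So the ray
starts below $S_s$ and satisfies $u<s+c_0z/3$ throughout. On $S_s$,
\eqref{nolag} gives $u\rs s+c_0z/2$. The ray therefore never crosses $S_s$.

ii) Take $r\ll c_0$ and $s=\ts-c_0z(x)/8$. By i), the lifts of paths in the
ball stay in the compact set $J^-(S_s)\cap J^+(\bar\Sigma)$. They stay away
from $\scri$, since their depth is bounded below. So all paths in the ball
lift, and the ball is simply connected.
\end{pf}

For a particle with velocity $p$ at a far point, define the energy
$$\mathcal E=-\bar g(I_\lambda p,\partial_t).$$
By Theorem \ref{far} it is independent of the ray $\lambda$ up to a factor
$1+O(z)$. Since $p$ is a unit vector,
\begin{equation}\label{mass}
\mathcal E\rs c/z .
\end{equation}

\begin{lem}\label{step}
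Let a particle pass through a point $x\in\mathcal R$ of depth $z$. Then it has
an earlier far point $x'$, of depth between $z/2$ and $2z$, such that
$$t(x')\ls t(x)-cz,\qquad u(x')\ls u(x)-cz,\qquad
\mathcal E(x)\ls(1+Cz)\mathcal E(x').$$
\end{lem}

\begin{pf}
Let $\gamma$ be the particle, with $\gamma(0)=x$ and proper time $s$. Work in
the neighborhood given by Lemma \ref{room}, and put $X=\Theta\circ\gamma$. Fix
a small constant $\rho\ll r$, and take $z_1\ll\rho^2$. Let $[-l,l]$ be the
largest symmetric interval on which $X$ stays in the closed ball of radius
$\rho$ about $X(0)$. By Theorem \ref{far} ii),
\begin{equation}\label{shell}
\bar g(\dot X,\dot X)=-1+O(z)|\dot X|^2 .
\end{equation}
In particular $|\dot X|\rs c$ and $\int_{-l}^l|\dot X|\,ds\ls C\rho$.

By Theorem \ref{far} i), the three functions $v_j\circ\gamma=\bar v_j\circ X$
of the chart are semiconvex. So the $\bar g$-acceleration $a$ of $X$ is a
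measure. Their second derivatives are bounded below by the Hessian of
$\bar v_j$ at $X_\lambda$, evaluated on $I_\lambda\dot\gamma$. The derivatives
of $\bar v_j$ of orders $1$ to $3$ have norm $O(z)$. Using part ii) of the
theorem, we obtain
\begin{equation}\label{past}
z^{-1}d\bar v_j(a)\rs-Cz|\dot X|^2 .
\end{equation}

For a bound in the opposite direction we use a point in the future. The sum of
the three null covectors $d\bar v_j$ is timelike. Let $\bar y$ be the point at
Lorentzian distance $r/100$ from $X(0)$, in the future direction dual to this
sum. Put $\bar\Phi=\cos\tau_{\bar g}(\cdot,\bar y)$. On the ball of radius
$\rho$ we have $d\bar\Phi=\sum c_jz^{-1}d\bar v_j$ with $c\ls c_j\ls C$. The
three covectors form a basis, so \eqref{past} gives
$$d\bar\Phi(a)\rs c|a|-Cz|\dot X|^2 .$$

Put $\Phi=\cos\tau_g(\cdot,\Theta^{-1}\bar y)$, where the distance is taken
inside our neighborhood. Causal curves from the arc of $\gamma$ to
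$\Theta^{-1}\bar y$ stay in a compact part of this neighborhood. So Lemma
\ref{conv} i) applies. Comparing $g$ with the metrics $\bar g\pm Cz\,e$, we see
that
$$D=\bar\Phi\circ X-\Phi\circ\gamma$$
satisfies $|D|\ls Cz$. The Hessian of $\bar\Phi$ is $\bar\Phi\bar g$. With
\eqref{shell}, this gives
$$D''\rs-D+d\bar\Phi(a)-Cz|\dot X|^2\rs c|a|-Cz|\dot X|^2 .$$
Integrating against $\chi(s)=l-|s|$ yields
\begin{equation}\label{tent}
\int\chi|a|\ls Cz+Cz\int\chi|\dot X|^2 .
\end{equation}

In coordinates $|\ddot X|\ls|a|+C|\dot X|^2$. Hence
$$\sup\chi|\dot X|\ls C\rho+C\int\chi|a|+C\int\chi|\dot X|^2,\qquad
\int\chi|\dot X|^2\ls C\rho\sup\chi|\dot X| .$$
For small $\rho$, these inequalities and \eqref{tent} give
$$\int\chi|a|\ls Cz,\qquad\int\chi|\ddot X|\ls C\rho^2 .$$
The curve reaches the boundary of the ball at $s=l$ or at $s=-l$. So
$|\dot X|$ is comparable to $\rho/l$ on $[-l/2,l/2]$.

Take $x'=\gamma(-l/2)$. The inequalities for $t$ and $u$ follow from
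\eqref{shell}. By \eqref{ban}, $\mathcal L_{\partial_t}\bar g$ is bounded. The
variation of $\bar g(\dot X,\partial_t)$ on $[-l/2,0]$ is therefore at most
$$C\int_{[-l/2,0]}\big(z^{-1}|a|+|\dot X|^2\big)\ls C/l .$$
This proves the last inequality, since $\mathcal E$ is comparable to
$\rho/(lz)$.
\end{pf}

\begin{thm}\label{conf}
There is $z_2>0$, depending on the solution, such that $\mathcal R$ contains no
matter at depth less than $z_2$.
\end{thm}

\begin{pf}
Start from a point of $\mathcal R$ on a particle. Apply Lemma \ref{step}
repeatedly, until we leave $\mathcal R$. This takes finitely many steps,
because the depth is bounded below on a compact arc of the particle and $t$
drops by at least $cz$ at each step. For the same reason the depths of the
successive points have sum at most $C\ts$. So $\mathcal E$ at the starting
point is at most $e^{C\ts}$ times its value at the last point.

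The last point has $u\ls\ts$, and either $z>z_1$ or $t<0.8\ts$. By Lemma
\ref{room} i) it lies in the past of $S_s$, where
$s=\max(0.9\ts,\ \ts-c_0z_1/8)$ does not depend on the particle. Between
$\Sigma$ and $S_s$ the particles stay outside a collar, hence in a compact
subset of $M$. They come from the compact support of $f_0$, so their velocities
are bounded there. Thus $\mathcal E$ is bounded on the matter in $\mathcal R$.
We conclude by \eqref{mass}.
\end{pf}

\subsection{Conclusion :}

The circles $\{t=s\}\subset\scri$, $0\ls s<\ts$, lie in the surfaces $S_s$ and
so are acausal in $\bar M$. Let $x$ tend to a point of such a circle, with
$s>\ts/2$. Then $\liminf v_0(x)\rs s$. By acausality, the rays which realize
$v_0(x)$ shrink to that point. So the points of a thin enough collar are far,
and the charts are the identity there.

Take $z_2\ls z_1$ and consider the model region
$$\mathcal U=\{0<z<z_2/2,\ t>0.9\ts,\ u<\ts\}.$$
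Over the angular interval of a chart, we lift paths starting from the thin
collar. Lemma \ref{room} i) keeps the lifts in compact sets. This gives an
inverse of $\Theta$ on the corresponding part of $\mathcal U$, and also on a
slightly larger region, extended in angle and toward the past.

The image of this inverse is simply connected. It contains the rays of the
points lying over $\mathcal U$, and it is vacuum by Theorem \ref{conf}. On it
the development does not depend on the path. So $x\mapsto X_\lambda$ is a local
isometry which does not depend on $\lambda$. Since
$v_j(x)=\bar v_j(X_\lambda)$, it coincides with every chart. The local inverses
therefore fit together into an isometric embedding of $\mathcal U$ in $M$.

Let $\epsilon\ll z_2$. For $s$ close to $\ts$, consider the spacelike annulus
$$\mathcal A=\{u=s,\ z\ls\epsilon\}\subset\mathcal U .$$
It is acausal in $M$. Indeed $v_0\rs s-2\epsilon$ on $\mathcal A$, while a past
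causal curve from $\mathcal A$ can leave $\mathcal U$ only at points where
$v_0$ is smaller than this.

Now keep only $I^-(\mathcal A)\cup I^-(S_{0.9\ts})$ in $M$. Attach to it, along
$\mathcal A$, the interior of the future domain of dependence of $\mathcal A$
in $\B\cup\{z=0\}$. The result is a development of the data. Its conformal
infinity contains all the circles $0\ls t<s+c_0\epsilon/4$. For $s$ close to
$\ts$ this goes beyond $\ts$, which contradicts the maximality of $M$. This
proves Theorem \ref{main}, given Theorem \ref{far}.

\section{Null cones near infinity :}

\subsection{Definitions :}

This section proves Theorem \ref{far}. It uses only subsection 1.3 and the
definitions of subsection 1.4.

Let $\bar z$ be a small constant such that
$\{0<z\ls10\bar z,\ 0\ls t\ls0.9\ts\}$ is a collar. Let $v_0(x)\rs\ts/2$. Let
$\lambda$ be a ray of $x$, from $Q$, of depth $z\ls\bar z$. Let $\lambda'$ be
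any other ray of $x$, from $Q'$. Both lie in the achronal graph
$$\mathcal N=\partial J^-(\{x\}\cup\bar\Sigma),$$
and they meet in $M$ only at $x$. We apply Lemma \ref{wrap} to the arc
$\lambda\cup\lambda'$. Identifying $\B$ locally with $AdS$, the holonomy $h$
satisfies
\begin{equation}\label{rel}
X_\lambda=h(X_{\lambda'}),\qquad I_\lambda=dh\circ I_{\lambda'} .
\end{equation}

By \emph{rescaled coordinates} we mean the Poincar\'e coordinates at $Q$
divided by $z$. In them $X_\lambda$ is at bounded distance from the origin, and
its depth is $1+O(z)$. We want to prove that $h=id+O(z)$ in these coordinates.

\subsection{First comparison of two rays :}

\begin{lem}\label{weak}
After reversing the orientation if necessary, the following statements hold.

i) $0\ls\xi'^\pm\ls Cz$.

ii) In rescaled coordinates, $h$ is within $O(\sqrt z)$ of a bounded
translation in $\xi^\pm$.

iii) Consider the past null directions at $x$ which lie counterclockwise
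between $\lambda$ and $\lambda'$. Their images under $I_\lambda$ generate null
geodesics which stay in a bounded region of the rescaled coordinates until they
reach the boundary.
\end{lem}

\begin{pf}
A past null geodesic from $X_\lambda$ ends at a boundary point $(b^+,b^-)$ of
$AdS$. Turn its direction once counterclockwise, starting from that of
$\lambda$. Then each of $b^\pm$ increases from $0$ to $2\pi$. Since the
endpoint is earlier than $X_\lambda$, we have $b^+-b^-\ls Cz$. Put
$\delta^\pm=2\tan(b^\pm/2)-\xi^\pm(X_\lambda)$, where
$\xi^\pm(X_\lambda)=O(z)$ are Poincar\'e coordinates. The equation of the light
cone is
\begin{equation}\label{cone}
\delta^+\delta^-=-\hat z^2,
\end{equation}
where $\hat z=z+O(z^2)$ is the Poincar\'e depth of $X_\lambda$.

For the direction of $\lambda'$ we have $b^\pm=\phi^\pm(\xi'^\pm)$. By
\eqref{H}, for each sign,
\begin{equation}\label{chain}
0\ls y(\xi')\ls b\ls y(\xi'-2\pi)+2\pi\ls2\pi .
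\end{equation}
By \eqref{cone} one of the $|\delta^\pm|$ is at most $\hat z$. The two cases
are treated alike, so say $|\delta^+|\ls\hat z$. Then $b^+$ is within $Cz$ of
$0$ or of $2\pi$. So one of the two inequalities \eqref{H} is within $Cz$ of
equality at $\xi'^+$. A nonnegative function with bounded second derivative has
derivative $O(\sqrt z)$ at any point where it is $O(z)$. By \eqref{dist}, it
follows that $(\phi^+)'(\xi'^+)\rs c$.

The ray $\lambda'$ is orthogonal at $Q'$ to a direction with
$\frac13\ls d\xi^-/d\xi^+\ls3$. Its development is orthogonal to the image of
this direction, and also to the curve \eqref{cone}. So at the endpoint that
curve satisfies
$$\frac{db^-}{db^+}\ls3\,\frac{(\phi^-)'(\xi'^-)}{(\phi^+)'(\xi'^+)}\ls C .$$
On the other hand, differentiating \eqref{cone} gives
$db^-/db^+\rs cz^{-2}\min(|\delta^-|,1)^2$. Hence $|\delta^-|\ls Cz$ as well.

So each of $b^\pm$ is within $Cz$ of $0$ or $2\pi$. By \eqref{chain},
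$\xi'^\pm$ is within $Cz$ of the same value. The pair $(2\pi,0)$ is excluded by
$b^+-b^-\ls Cz$. The pair $(0,2\pi)$ would give $t(Q')=t(Q)-\pi+O(z)$, whereas
$|t(Q')-t(Q)|\ls1/N$. Reversing the orientation exchanges the two remaining
pairs, so we may assume that the pair is $(0,0)$. This proves i).

Now $\phi-y=O(z)$, $\phi'-y'=O(\sqrt z)$ and $\phi''=O(1)$ at $\xi'$, which
gives ii). For the directions between $\lambda$ and $\lambda'$, monotonicity
gives $0\ls b^\pm\ls Cz$. This proves iii).
\end{pf}

In particular all the rays of $x$ have depth $z(1+O(\sqrt z))$. In coordinates,
the maps $I_\lambda$ agree up to a relative error $O(\sqrt z)$.

\begin{lem}\label{semi}
Theorem \ref{far} i) holds at $x$. Each $v_j$ is semiconvex near $x$, and its
Clarke differential at $x$ is the convex hull of the covectors
$d\bar v_j\circ I_\lambda$, where $\lambda$ runs over the rays which realize
$v_j(x)$.
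\end{lem}

\begin{pf}
Choose a point $x_1$ of $\lambda$ in a collar. For small $V$, consider the
generator of the level set of $\bar v_j$ through $\exp_{X_\lambda}I_\lambda V$.
It passes close to $x_1$. Start it there, and move the starting point to the
past by $C_1|V|^3$. If $C_1$ is large, Lemma \ref{comp} transfers the resulting
geodesic to a causal curve in $M$. This curve has the same starting point and
ends at $\exp_xV$. Since $v_j\rs\bar v_j$ in the collar, the inequality
follows.

Nearby points also have rays of small depth, so these support functions exist
there too, with locally uniform $C^2$ bounds. This gives the semiconvexity. The
description of the differential follows from the compactness of the set of
rays.
\end{pf}

\subsection{The flux through a sector of the cone :}

The rays $\lambda$, $\lambda'$ and the short arc of $\partial\mathcal N$ from
$Q$ to $Q'$ bound a disk $S\subset\mathcal N$. We call it their \emph{sector}.
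We do not yet know that $S$ lies on the cone of $x$, since it might reach down
to $\Sigma$.

Let $O(x)=I^-(x)\cap\bar\Sigma$. We say that $x$ is \emph{good} if, for any two
of its rays, the loop $\pi(\partial S)$ is contractible in $O(x)$. This loop is
a Jordan curve. So for a good point $\pi(S)\subset O(x)$, and
$S\subset\partial J^-(x)$.

\begin{lem}\label{sharp}
If $x$ is good, then $h=id+O(z)$ in rescaled coordinates.
\end{lem}

\begin{pf}
The sector is covered by null generators of $\partial J^-(x)$. They meet only
at their endpoints, and their directions lie between those of $\lambda$ and
$\lambda'$. Apply Lemma \ref{prod} with these generators as arcs, after
trimming $S$ in the collar. Thus $h$ is a limit of products
$h_m=\exp Z_1\cdots\exp Z_m$ of positive rotations.

By Lemma \ref{weak} iii), in rescaled coordinates each $Z_i$ is based at a
point with bounded $\xi_0^\pm$ and bounded depth. Let $\mu_i\rs0$ be the sum of
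the two leading coefficients in \eqref{rot}. It equals $P^0$ divided by the
depth. All the other coefficients in \eqref{rot} are then bounded by $C\mu_i$,
so
$$|Z_i|\ls C\mu_i .$$

Let $h_j$ be the partial products, and put $F_j=\mu_1+\dots+\mu_j$. As long as
$F_j$ is small, we have $h_j=id+O(F_j)$ and
$$\sum_\pm\frac{(h_j^\pm)''}{(h_j^\pm)'}(0)=2F_j+O(F_j^2).$$
By positivity $id\ls h_j\ls h_m$. So $h_j$ satisfies \eqref{H} up to an error
which tends to zero, and therefore it satisfies \eqref{dist}. After rescaling,
\eqref{dist} says that the left side above is $O(z)$. The increments $\mu_i$
are arbitrarily small, so induction on $j$ gives $F_m\ls Cz$. Hence
$h_m=id+O(z)$.
\end{pf}

\subsection{Proof of Theorem \ref{far} :}

It remains to show that points of small depth are good. We use the function
$$\psi=v_1+v_2+v_3+v_4-4v_0 .$$
We have $\sum a_j=0$ and $\sum a_j'^2=1/2$. So by \eqref{vbar} the
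corresponding model function is $\beta z+O(z^2)$, where
$$\beta=\sum_j\Big(1-\sqrt{1-a_j'^2}\Big)\rs\frac14 .$$
At a point with $v_0\rs\ts/2$ and a ray of depth $z\ls\bar z$, the three
preceding lemmas give the following facts.

\medskip
a) $\psi\ls Cz$.

b) Every element of the Clarke differential of $\psi$ is
$(\beta\,dz+O(\sqrt z))\circ I_\lambda$, where the error is measured in
coordinate components. So it is positive on the convex cone spanned by the
future tangent vectors of the rays. In particular $\psi$ increases along rays.

c) If the point is good, then $\psi\rs z/5$.

\medskip
If all the rays of $x$ and the model sectors between them lie in a collar, then
$x$ is good, because these sectors provide the contractions. Goodness is also
an open condition. Indeed rays subconverge to rays, and a compact subset of
$O(x)$ lies in $O(x')$ for all $x'$ near $x$.

Call a point \emph{shallow} if $v_0\rs\ts/2$ and it has a ray of depth at most
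$\bar z/2$. Suppose that $x_0$ is shallow and not good. Let $\mathcal S$ be the
set of shallow points of $J^-(x_0)$ which are not good. It is a compact subset
of $M$, because points of $J^-(x_0)$ of very small depth have their rays in a
collar. Let $x$ minimize $\psi$ on $\mathcal S$. By the choice of $\bar z$ we
have $v_0(x)\rs0.8\ts$. We claim that
\begin{equation}\label{claim}
\psi(x)\rs\bar z/10 .
\end{equation}

Let $W$ be the set of points $\exp_x(-V)$, where $V$ is a small nonzero vector
in the convex cone of b). This set is connected and lies in $J^-(x)$. It
contains a final piece of every ray of $x$. By b), $\psi<\psi(x)$ on $W$.

Suppose first that some point of $W$ is not shallow. Its rays have depth
between $\bar z/2$ and $\bar z$. So one of them passes through a shallow point
of depth exactly $\bar z/2$. At that point $\psi<\psi(x)$, so it is good. Then
c) gives \eqref{claim}.

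Suppose now that all the points of $W$ are shallow. Then they are all good. For
$x'\in W$, take a ray of $x'$ and continue it by the short geodesic to $x$. Its
projection is a path in $O(x)$ from a short boundary arc to $\pi(x)$. The
homotopy class of this path does not depend on the ray, because $x'$ is good
and $O(x')\subset O(x)$. It is locally constant in $x'$, by compactness of the
set of rays. Since $W$ is connected, all the rays of $x$ have the same class.
So $x$ is good, which is a contradiction. This proves \eqref{claim}.

It follows that $\psi(x_0)\rs\bar z/10$. By a), the depth of $x_0$ is at least
$c\bar z$. We take $z_0$ smaller than this, so that every far point is good.

Part i) of Theorem \ref{far} is contained in Lemma \ref{semi}. By \eqref{rel}
and Lemma \ref{sharp}, the pairs $(X_\lambda,I_\lambda)$ given by the different
rays of a far point agree up to $O(z)$, measured with $e$. Recall that
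$v_j(x)=\bar v_j(X_\lambda)$ for the rays which realize $v_j(x)$. Together with
Lemma \ref{semi}, this gives the two estimates in ii). In particular every
element of the Clarke differential of $\Theta$ is invertible. By Clarke's
inverse function theorem \cite{cl}, $\Theta$ is a bi-Lipschitz homeomorphism
near $x$. This completes the proof of Theorem \ref{far}, and with it the proof
of Theorem \ref{main}. \hfill$\square$

\end{document}
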